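\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Crit}{Crit}

\begin{document}

\title[Symmetries of generic flows]{Symmetries of generic flows: a short proof of triviality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
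Obata proved that a $C^1$-generic vector field with finitely many sinks and sources has quasi-trivial diffeomorphism centralizer, and that this centralizer is trivial if there are also at most countably many chain-recurrent classes. We give a short proof that needs neither hypothesis: every $C^1$-diffeomorphism commuting with a $C^1$-generic flow is a time-$t$ map of that flow. The proof uses two explicit perturbations and classical genericity theorems.
\end{abstract}

\maketitle

\section{Introduction}

A flow commutes with its own time-$t$ maps, and one expects a typical flow to have no other symmetry.

Throughout, $M$ is a closed connected Riemannian manifold of dimension $d\geq1$. In discrete time, Smale \cite{Sm} asked whether a generic diffeomorphism of $M$ commutes only with its powers. In the $C^1$ topology this was proved by Togawa \cite{To} among Axiom A diffeomorphisms, and by Bonatti--Crovisier--Wilkinson \cite{BCW} in general.

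In continuous time, Leguil--Obata--Santiago \cite{LOS} showed that any vector field commuting with a $C^1$-generic vector field $X$ is the product of $X$ by an invariant function. Bonomo--Varandas \cite{BV} obtained a constant factor for generic sectional Axiom A fields. Diffeomorphisms commuting with generic $C^\infty$ hyperbolic flows were studied by Bakker--Fisher--Hasselblatt \cite{BFH}.

Let $\X^r(M)$ be the space of $C^r$ vector fields, and let $X_t$ be the flow of $X\in\X^1(M)$. The \emph{$C^1$-centralizer} of $X$ is
\[
\Z^1(X)=\{f\in\mathrm{Diff}^1(M): f\circ X_t=X_t\circ f\text{ for all }t\in\R\}.
\]
It is \emph{quasi-trivial} if each of its elements has the form $x\mapsto X_{\tau(x)}(x)$ with $\tau:M\to\R$ continuous, and \emph{trivial} if $\tau$ can always be taken constant.

\begin{question}[Obata \cite{Ob}]\label{q}
Does quasi-triviality, or even triviality, hold on a residual subset of $\X^1(M)$?
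\end{question}

The main theorem of \cite{Ob} gives a residual set in which every field with finitely many sinks and sources has quasi-trivial $C^1$-centralizer. The centralizer is trivial if the field also has at most countably many chain-recurrent classes. Our aim is a simpler proof of that theorem. The argument does not use either hypothesis, so it answers Question \ref{q} as well.

\begin{maintheorem}\label{thm}
For every $X$ in a residual subset of $\X^1(M)$, we have $\Z^1(X)=\{X_t:t\in\R\}$.
\end{maintheorem}

Thom conjectured that a generic vector field has no nonconstant first integral. This is known for first integrals of class $C^d$ (see \cite{CDS} for the history), and the $C^1$ case is left open in \cite{LOS,Ob}. Our proof settles that case, though not the case of continuous first integrals.

\begin{maincorollary}\label{cor}
Let $d\geq2$. For a $C^1$-generic $X$, every $C^1$ first integral is constant, and every $C^1$ vector field whose flow commutes with that of $X$ is a constant multiple of $X$.
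\end{maincorollary}

Theorem \ref{thm} follows by a connectedness argument from two propositions.

\begin{proposition}\label{p.approx}
Let $d\geq2$. For every $X$ in a residual subset of $\X^1(M)$, each $f\in\Z^1(X)$ is a uniform limit of homeomorphisms $g_k$ that commute with the flow, have a common bi-Lipschitz constant, and satisfy
\[
g_k(x)\in\{X_t(x):|t|\leq n_k\}\quad\text{for all }x\in M,
\]
where $n_k$ does not depend on $x$.
\end{proposition}

\begin{proposition}\label{p.constant}
Let $d\geq2$. For every $X$ in a residual subset of $\X^1(M)$ the following holds. If $f\in\Z^1(X)$ and $f(x)=X_{\tau(x)}(x)$ on an open set without singularities, with $\tau$ of class $C^1$, then $\tau$ is locally constant.
\end{proposition}

The proof in \cite{Ob} follows the scheme of \cite{BCW}. It relies on the genericity of two unbounded distortion properties \cite{LOS,BV}, on dominated splittings away from the Newhouse phenomenon \cite{ABC}, and on the connecting lemma for pseudo-orbits \cite{BC}. It then extends $\tau$ to each kind of periodic orbit and singularity. We use none of this. What we quote is collected in Theorems \ref{t.classical} and \ref{t.fort}, and dates from before 1970.

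The main saving is in Proposition \ref{p.approx}. We take two ideas from \cite{BCW}: comparing Jacobians along orbits, which builds on \cite{To}, and the generic continuity of the bi-Lipschitz centralizer. In \cite{BCW} continuity is used at the end, to pass from a dense set to a residual one. We use it at the start. It says that $f$ survives, up to a small error, every perturbation of a certain fixed $C^1$ size. We perturb by that size in thinner and thinner tubes around an orbit segment. The perturbations vanish in the limit, but they force the limit symmetry to keep the midpoint of the segment inside the segment. The path used for Proposition \ref{p.constant} is modelled on Brin's quadrilateral from the theory of accessibility \cite{Br,DW}.

Section \ref{s.prelim} fixes notation and gives the basic perturbation. The two propositions are proved in Sections \ref{s.approx} and \ref{s.constant}, Theorem \ref{thm} in Section \ref{s.thm}, and Corollary \ref{cor} in Section \ref{s.remark}.

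\section{Preliminaries}\label{s.prelim}

\subsection{Notation for vector fields}

On $\X^1(M)$ we use the norm $\|X\|_1=\sup_M(|X|+|\nabla X|)$, where $|\nabla X|$ is the operator norm. For $I\subset\R$ we write $X_I(x)=\{X_t(x):t\in I\}$. The \emph{critical elements} of $X$ are its singularities and periodic orbits, and $\Crit(X)$ is their union. We put
\[
M_X=\{x:X(x)\neq0\},\qquad M^*=M\setminus\Crit(X).
\]
Thus $x\in M^*$ if and only if $t\mapsto X_t(x)$ is injective. If all critical elements are hyperbolic, there are countably many of them, so $M^*$ has full volume when $d\geq2$. By Liouville's formula,
\[
J^X_t(x):=\log|\det DX_t(x)|=\int_0^t\dv X(X_s(x))\,ds.
\]

\subsection{Generic properties and the bi-Lipschitz centralizer}

\begin{theorem}\label{t.classical}
Let $d\geq2$.
\begin{enumerate}
\item \textup{(Kupka--Smale; see \cite[Chapter 3]{PdM})} For $r\geq1$, all critical elements of a generic $X\in\X^r(M)$ are hyperbolic.
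\item \textup{(Pugh \cite{Pu})} For a generic $X\in\X^1(M)$, the set $\Crit(X)$ is dense in the non-wandering set. In particular it is nonempty.
\item \textup{(Peixoto \cite{Pe}, Pugh; see \cite[Chapter 4]{PdM})} If $d=2$, the non-wandering set of a generic $X\in\X^1(M)$ consists of finitely many critical elements.
\end{enumerate}
\end{theorem}

\begin{theorem}[Fort \cite{Fo}]\label{t.fort}
An upper semicontinuous map from a Baire space to the nonempty compact subsets of a compact metric space is continuous, for the Hausdorff distance, at every point of a residual set.
\end{theorem}

For an integer $L\geq1$, consider the homeomorphisms $g$ of $M$ such that $g$ and $g^{-1}$ are $L$-Lipschitz. By Arzel\`a--Ascoli they form a compact space for the uniform distance. Let $\Z_L(X)$ be the closed subset of those that commute with the flow of $X$. It contains the identity, and $\Z^1(X)\subset\bigcup_L\Z_L(X)$. The next lemma is the flow version of two observations in \cite{BCW}.

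\begin{lemma}\label{l.lip}
Let $Y\in\X^1(M)$.
\begin{enumerate}
\item If $Y^j\in\X^1(M)$ converge to $Y$ in the $C^0$ topology and $g_j\in\Z_L(Y^j)$, then a subsequence of $(g_j)$ converges to an element of $\Z_L(Y)$.
\item If $g\in\Z_L(Y)$, then $|J^Y_t(g(x))-J^Y_t(x)|\leq2d\log L$ for all $x$ and $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Gronwall's inequality, $Y^j_t\to Y_t$ uniformly for each $t$. Together with compactness, this gives (1). The map $g$ changes volumes by a factor between $L^{-d}$ and $L^d$. So for any ball $B$ centered at $x$, the ratios
\[
\frac{\vol Y_t(B)}{\vol B}\qquad\text{and}\qquad
\frac{\vol Y_t(g(B))}{\vol g(B)}=\frac{\vol g(Y_t(B))}{\vol g(B)}
\]
differ by a factor of at most $L^{2d}$. Shrinking $B$ gives (2).
\end{proof}

\subsection{Changing the divergence along an orbit segment}

Fix a smooth function $\beta:[0,\infty)\to[0,1]$ with $\beta=1$ on $[0,1/2]$, $\beta=0$ on $[1,\infty)$ and $|\beta'|\leq3$. The following is an elementary flow version of Franks' lemma \cite{Fr}.

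\begin{lemma}\label{l.franks}
Let $X\in\X^1(M)$, let $x\in M^*$, and let $\varphi:\R\to[-\eps,\eps]$ be smooth with support in $(-n,n)$. For every small $\rho>0$ there is $Z^\rho\in\X^1(M)$, supported within distance $\rho$ of $X_{\supp\varphi}(x)$, such that $|Z^\rho|\leq\eps\rho$, $\|Z^\rho\|_1\leq5\eps$ and
\[
Z^\rho(X_t(x))=0,\qquad \dv Z^\rho(X_t(x))=(d-1)\varphi(t)\qquad\text{for }|t|\leq n.
\]
\end{lemma}

\begin{proof}
The arc $X_{[-n,n]}(x)$ is embedded and of class $C^2$. So the map $(t,v)\mapsto\exp_{X_t(x)}v$, defined for $|t|<n$ and small $v\perp X(X_t(x))$, is a $C^1$-diffeomorphism onto an open tube. On this tube the radial field $V(\exp v)=\frac{d}{ds}\big|_{s=1}\exp(sv)$ is $C^1$, and $|V|=|v|$. Along the arc, $\nabla V$ is the orthogonal projection onto $X^\perp$, which has trace $d-1$. Set
\[
Z^\rho=\varphi(t)\,\beta(|V|/\rho)\,V,
\]
extended by zero. Then $|\nabla Z^\rho|\leq4\eps|\nabla V|+O(\rho)\leq4\eps+o(1)$ as $\rho\to0$. The other properties are immediate.
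\end{proof}

\section{Proof of Proposition \ref{p.approx}}\label{s.approx}

By Lemma \ref{l.lip}(1), each map $Y\mapsto\Z_L(Y)$ is upper semicontinuous on $\X^1(M)$. So a generic $X$ is a continuity point of all these maps and has only hyperbolic critical elements. Fix such an $X$, an element $f\in\Z_L(X)$ and $\delta>0$. It suffices to find $g\in\Z_L(X)$ and $n$ such that $\dist(f,g)\leq\delta$ and $g(x)\in X_{[-n,n]}(x)$ for all $x$.

By continuity, there is $\eps>0$ such that $\Z_L(Y)$ has an element within $\delta$ of $f$ whenever $\|Y-X\|_1\leq5\eps$. Choose $n$ and a smooth $\varphi:\R\to[0,\eps]$, supported in $(0,n)$, with
\[
\kappa:=(d-1)\int\varphi>4d\log L.
\]
Since $M^*$ has full volume and orbits have zero volume, there is a dense sequence of points $x_i\in M^*$ lying on distinct orbits. The arcs $\Gamma_i=X_{[-n,n]}(x_i)$ are pairwise disjoint.

\begin{lemma}\label{l.induction}
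Let $m\geq0$. Suppose that $\|Y-X\|_1\leq5\eps$ and that $Y=X$ near $\Gamma_1\cup\dots\cup\Gamma_m$. Then there is $g\in\Z_L(Y)$ with $\dist(f,g)\leq\delta$ and $g(x_i)\in\Gamma_i$ for $1\leq i\leq m$.
\end{lemma}

\begin{proof}
We use induction on $m$. The case $m=0$ is the choice of $\eps$. For $m\geq1$, apply Lemma \ref{l.franks} to $X$, $x=x_m$ and $\varphi$, and put $Y^\rho=Y+Z^\rho$. For small $\rho$, the support of $Z^\rho$ is disjoint from that of $Y-X$ and from $\Gamma_1,\dots,\Gamma_{m-1}$. So the induction hypothesis applies to $Y^\rho$ and gives $g_\rho\in\Z_L(Y^\rho)$. Since $Y^\rho\to Y$ uniformly, the maps $g_\rho$ converge along some sequence $\rho\to0$ to a map $g\in\Z_L(Y)$. This map satisfies $\dist(f,g)\leq\delta$ and $g(x_i)\in\Gamma_i$ for $i<m$.

Suppose that $g(x)\notin\Gamma_m=Y_{[-n,n]}(x)$. Then the arcs $Y_{[0,n]}(g(x))$ and $Y_{[0,n]}(x)$ are disjoint, so $Y_{[0,n]}(g_\rho(x))$ eventually misses the support of $Z^\rho$. Hence
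\[
J^{Y^\rho}_n(g_\rho(x))=J^Y_n(g_\rho(x))\longrightarrow J^Y_n(g(x)),
\qquad\text{whereas}\qquad J^{Y^\rho}_n(x)=J^Y_n(x)+\kappa.
\]
Let $\Delta=J^Y_n(g(x))-J^Y_n(x)$. Lemma \ref{l.lip}(2), applied to $g_\rho$, gives $|\Delta-\kappa|\leq2d\log L$ in the limit. Applied to $g$, it gives $|\Delta|\leq2d\log L$. This contradicts the choice of $\kappa$.
\end{proof}

Take $Y=X$. The maps satisfying the conclusion of Lemma \ref{l.induction} form a nonempty compact set, which decreases with $m$. So a single $g$ satisfies it for all $m$. The set $\{x:g(x)\in X_{[-n,n]}(x)\}$ is closed and contains every $x_i$, so it is $M$. \qed

\section{Proof of Proposition \ref{p.constant}}\label{s.constant}

For $x\in M_X$ and $v\in T_xM$, let $P^X_tv$ be the component of $DX_t(x)v$ orthogonal to $X(X_t(x))$. Define the \emph{cost} of $v$ by
\[
c_X(v)=\inf_{t\in\R}\frac{|P^X_tv|}{|X(X_t(x))|}.
\]
The normalization is that of Liao's scaled linear Poincar\'e flow (see \cite{GY}). The cost of a piecewise $C^1$ path $\gamma$ in $M_X$ is $\int c_X(\gamma')$. Moving along an orbit, in either direction, costs nothing. We will see that the variation of $\tau$ along a path is bounded by a multiple of its cost, so we look for paths of small cost.

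\begin{lemma}\label{l.path}
Let $B$ be an open ball in a smooth chart, $e$ a coordinate vector of that chart, and $K\geq1$. For an open and dense set of $X\in\X^1(M)$, there are $p\in B$, $h>0$ and a path in $B\cap M_X$ from $p$ to $p+he$ of cost less than $h/K$.
\end{lemma}

\begin{proof}
The function $c_X(v)$ is an infimum of continuous functions of $(X,v)$, and $c_X(v)\leq|v|/|X(x)|$. By Fatou's lemma, the cost of a fixed path is upper semicontinuous in $X$. This proves openness.

For density, we may start from a $C^2$ field $X$ whose critical elements are hyperbolic. Choose in $B$ a $C^2$ flow box $\{|s|\leq3\ell,\ |z|\leq3\ell\}\subset\R\times\R^{d-1}$ in which $X=\partial_s$, with $\ell\leq1/4$. Let $Q=\{|s|\leq\ell,\ |z|\leq\ell\}$. Below, $C$ denotes constants that depend only on $X$, the chart and the flow box. Fix a small $\eps>0$ and put $\eta=\eps/(5K)$. We make two perturbations of size at most $C\eps$.

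\smallskip
\emph{Step 1: a contracted direction in the future, and one in the past.}
For $n\geq1$ we have $|X|\geq\exp(-Cn)$ on $X_{\pm n}(Q)$. Near a hyperbolic singularity, $|X|$ is comparable to the distance to that singularity. A change of variables therefore gives
\[
\int_Q\frac{\exp J^X_{\pm n}(x)}{|X(X_{\pm n}(x))|^d}\,d\vol(x)
\leq\int_{\{|X|\geq\exp(-Cn)\}}|X|^{-d}\,d\vol\leq Cn.
\]
So there is $x\in Q\cap M^*$ at which the left integrand is at most $Cn$ for both signs. Translate the coordinates so that $x=(0,0)$.

For large $n$, apply Lemma \ref{l.franks} at $x$ to an odd function $\varphi$ that vanishes on $[-1,1]$ and satisfies $\int_0^n\varphi=\int_0^{-n}\varphi=-\eps n/2$. Put $Y=X+Z^\rho$, with $\rho$ so small that $Y=\partial_s$ near $[-2\ell,2\ell]\times\{0\}$. The two linear maps $v\mapsto P^Y_{\pm n}v/|Y(Y_{\pm n}(x))|$, restricted to $X(x)^\perp$, have determinants of absolute value
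\[
\frac{|X(x)|\exp J^Y_{\pm n}(x)}{|X(X_{\pm n}(x))|^d}\leq Cn\exp(-\eps n/2).
\]
This tends to $0$ as $n\to\infty$, and both maps vanish on $\partial_s$. So we can fix $n$ for which there are Euclidean unit vectors $v^+,v^-\in\R^{d-1}$, viewed as tangent to $\{s=0\}$ at $x$, with
\begin{equation}\label{e.contract}
|P^Y_{\pm n}v^\pm|<\eta\,|Y(Y_{\pm n}(x))|.
\end{equation}
Changing a sign if necessary, we assume $\langle v^+,v^-\rangle\geq0$.

\smallskip
\emph{Step 2: a quadrilateral that fails to close.}
Let $r>0$ be small, $h=\eps r$ and $p=(\ell,0)$. The point $p+he$ has flow box coordinates $(s_r,z_r)$, with $s_r$ close to $\ell$ and $|z_r|\leq C\eps r\leq r/2$. Take a smooth $\chi\geq0$ with integral $1$ and support in $(-\ell/2,\ell/2)$, depending only on $\ell$. Put
\[
W=Y+\chi(s)\,\beta(|z|/r)\,(0,z_r).
\]
Then $\|W-Y\|_1\leq C\eps$, and the $W$-orbit of $(-\ell,0)$ runs inside the box to $p+he$. The vectors $a=rv^-$, $b=rv^+$ and $a+b$ have lengths in $[r,2r]$. So $[-\ell,\ell]\times\{z\}$ is an orbit segment of $W$ for $z=a,\,b,\,a+b$.

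As $r\to0$, the support of $W-Y$ shrinks into the arc $Y_{[-\ell/2,\ell/2]}(x)$, which is disjoint from $Y_{[\ell,n]}(x)$ and $Y_{[-n,-\ell]}(x)$. Also $DY_{\pm\ell}(x)$ is the identity in our coordinates. Using the times $\pm(n-\ell)$, we deduce from \eqref{e.contract} and continuity that, for small $r$,
\[
c_W(v^\pm)<\eta\quad\text{at every point }(\pm\ell,z)\text{ with }|z|\leq2r.
\]
Now follow the path
\begin{multline*}
p=(\ell,0)\to(\ell,b)\rightsquigarrow(-\ell,b)\to(-\ell,a+b)\rightsquigarrow(\ell,a+b)\\
\to(\ell,a)\rightsquigarrow(-\ell,a)\to(-\ell,0)\rightsquigarrow p+he,
\end{multline*}
where $\rightsquigarrow$ denotes an orbit segment of $W$ and $\to$ a straight segment. Each straight segment has length $r$, and is parallel to $v^+$ in $\{s=\ell\}$ or to $v^-$ in $\{s=-\ell\}$. So the cost of this path for $W$ is at most $4\eta r<h/K$.
\end{proof}

\begin{lemma}\label{l.zero}
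For a generic $X\in\X^1(M)$, the following holds. If $\tau$ is a $C^1$ function on an open set $U\subset M_X$, and $|D\tau(v)|\leq C\,c_X(v)$ for some constant $C$ and all $v\in TU$, then $D\tau=0$.
\end{lemma}

\begin{proof}
Intersect the sets of Lemma \ref{l.path} over the charts of a finite atlas, the balls with rational center and radius, the coordinate vectors and the integers $K$. Let $X$ be in this intersection, and suppose $D\tau\neq0$. After multiplying $\tau$ by a constant, we have $D\tau(e)\geq1$ on one of these balls $B\subset U$, for some $e$, and $|D\tau|\leq Kc_X$ for some $K$. Integrating along the segment $[p,p+he]$, and then along the path of Lemma \ref{l.path}, gives $h\leq\tau(p+he)-\tau(p)<h$, which is absurd.
\end{proof}

Now let $X$ be as in Lemma \ref{l.zero}, and let $f$ and $\tau$ be as in Proposition \ref{p.constant}. The statement is local, so we may assume that $\tau$ is bounded. For every $t$ we have $f(X_t(x))=X_{\tau(x)}(X_t(x))$. Differentiating in $x$ along $v$, and writing $y=X_t(x)$, we get
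\[
D\tau(v)\,X(f(y))=\big(Df(y)-DX_{\tau(x)}(y)\big)\,DX_t(x)v.
\]
The operator in parentheses is bounded independently of $x$ and $t$, and it vanishes on $X(y)$. So the right side has norm at most $C|P^X_tv|$. On the left, $|X(f(y))|=|Df(y)X(y)|\geq|X(y)|/C$. Taking the infimum over $t$ gives $|D\tau(v)|\leq C^2c_X(v)$, and Lemma \ref{l.zero} applies. \qed

\section{Proof of Theorem \ref{thm}}\label{s.thm}

\subsection{Dimension at least two}\label{ss.two}

Let $X$ satisfy the conclusions of Theorem \ref{t.classical} and of Propositions \ref{p.approx} and \ref{p.constant}, and let $f\in\Z^1(X)$. Call $x$ \emph{nonrecurrent} if $x\notin\alpha(x)\cap\omega(x)$. Such a point lies in $M^*$, and it satisfies
\begin{equation}\label{e.nonrec}
X_{t_j}(x)\to x\ \text{ and }\ X_{-t_j}(x)\to x\quad\Longrightarrow\quad t_j\to0.
\end{equation}

If $d=2$, then $M^*$ is open, has finitely many components, and consists of nonrecurrent points, by Theorem \ref{t.classical}(3).

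If $d\geq3$, then $B\cap M^*$ is connected for every coordinate ball $B$. Indeed, given $p,q\in B\cap M^*$, the lines joining $p$ or $q$ to points of $B\cap\Crit(X)$ are covered by countably many $C^1$ images of $\R^2$. So $[p,z]\cup[z,q]\subset M^*$ for almost every $z\in B$. As $M^*$ is dense in $M$, it is connected too. It contains a nonrecurrent point: take a critical element, and a point outside it on its stable or unstable manifold.

In both cases, every component of $M^*$ contains a nonrecurrent point, and $B\cap M^*$ is connected for all small coordinate balls $B$ around a point of $M^*$.

\begin{lemma}\label{l.component}
On each connected component of $M^*$, the map $f$ coincides with some $X_t$.
\end{lemma}

\begin{proof}
Let $g_k\to f$ be the $L$-bi-Lipschitz maps given by Proposition \ref{p.approx}. For $x\in M^*$ there is a unique $\tau_k(x)$ with $g_k(x)=X_{\tau_k(x)}(x)$. The function $\tau_k$ is bounded and has closed graph in $M^*\times\R$, so it is continuous.

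Let $x_0$ be a nonrecurrent point of the given component, and put $t_k=\tau_k(x_0)$. Since $g_j(X_{t_k-t_j}(x_0))=g_k(x_0)$, we have
\[
\dist(X_{t_k-t_j}(x_0),x_0)\leq L\dist(g_k(x_0),g_j(x_0))\longrightarrow0\qquad(j,k\to\infty).
\]
The same holds with $j$ and $k$ exchanged. By \eqref{e.nonrec}, $(t_k)$ is a Cauchy sequence. Let $t$ be its limit, and put
\[
A=\{x\in M^*:\tau_k(x)\to t\}.
\]
Then $x_0\in A$, and $f=X_t$ on $\overline A$. It suffices to show that $A$ contains a neighborhood in $M^*$ of each $p\in\overline A\cap M^*$, for then $A$ is open and closed in $M^*$.

Take a $C^1$ flow box around $p$, with time coordinate $s$. Since $f(p)=X_t(p)$, we can choose $a>0$ and a small coordinate ball $B$ around $p$ such that $X_{[-a,a]}(\overline B)$ lies in the flow box, $B\cap M^*$ is connected, and $f(x)\neq X_{t\pm a}(x)$ for all $x\in\overline B$. For large $k$ the last condition also holds for $g_k$, so $\tau_k$ omits the values $t\pm a$ on $B\cap M^*$. This connected set meets $A$, so $|\tau_k-t|<a$ on it for large $k$.

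Letting $k\to\infty$ and using the density of $M^*$, we get $f(x)\in X_{[t-a,t+a]}(x)$ for all $x\in B$. Thus $f(x)=X_{\tau(x)}(x)$ on $B$, where
\[
\tau(x)=t+s\big(X_{-t}(f(x))\big)-s(x).
\]
This function is $C^1$, so Proposition \ref{p.constant} gives $\tau\equiv\tau(p)=t$. For $x\in B\cap M^*$, the sequence $\tau_k(x)$ is therefore bounded and satisfies $X_{\tau_k(x)}(x)\to X_t(x)$. Hence it converges to $t$, that is, $x\in A$.
\end{proof}

If $d\geq3$, then $M^*$ is connected and dense, so $f=X_t$ on $M$.

If $d=2$, consider the closed sets
\[
F_t=\{x\in M:f(x)=X_t(x)\text{ and }Df(x)=DX_t(x)\}.
\]
The components of $M^*$ are open and finite in number, so by Lemma \ref{l.component} finitely many of the $F_t$ cover $M$. They are pairwise disjoint. Indeed, a point of $F_t\cap F_{t'}$ with $t\neq t'$ would be fixed by $X_{t-t'}$ with derivative the identity, contrary to hyperbolicity. Since $M$ is connected, it equals a single $F_t$.

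\subsection{The circle}

Let $d=1$. We first show that, for generic $X$, no element of any $\Z_L(X)$ reverses orientation. For fixed $L$ this condition is open by Lemma \ref{l.lip}(1).

For density, start from a field that has the form $\lambda u\,\partial_u$, with $\lambda\neq0$, near each of its zeros, where $u$ is arclength from that zero. On the side $u>0$ of each zero, multiply the field by $1+\eps\psi(\log u)$. Here $\psi:\R\to[0,1]$ is smooth, equals $1$ on $[-2n,-n]$, vanishes outside $[-2n-1,-n+1]$, and satisfies $|\psi'|\leq2$. The perturbation has $C^1$ size $O(\eps)$, uniformly for large $n$. Call the new field $Y$.

An orientation-reversing $g\in\Z_L(Y)$ has a fixed point. This point is a zero of $Y$, since otherwise $g$ would be the identity on an open arc. Near that zero, the flow crosses $[e^{-2n},e^{-n}]$ in time $n/((1+\eps)|\lambda|)$. The image of this interval under $g$ contains $[-e^{-n}/L,-Le^{-2n}]$, so crossing it takes time at least $(n-2\log L)/|\lambda|$. The two crossing times must be equal, which is impossible for large $n$. This proves density.

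Generically, the zeros of $X$ are also hyperbolic, with pairwise distinct eigenvalues. Let $f\in\Z^1(X)$. If $X$ has no zero, then $M$ is a single orbit, so $f$ is some $X_t$. Otherwise $f$ fixes each zero and preserves orientation, so it preserves each complementary arc. Each arc is a single orbit, on which $f$ equals some $X_t$. The argument with the sets $F_t$ now applies unchanged. This completes the proof of Theorem \ref{thm}. \qed

\section{A remark on other centralizers}\label{s.remark}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $X$ be as in Section \ref{ss.two} and Lemma \ref{l.zero}. A $C^1$ first integral $\tau$ satisfies $D\tau(v)=D\tau(P^X_tv)$ for all $t$. Hence $|D\tau(v)|\leq\sup|D\tau|\,\sup|X|\,c_X(v)$. By Lemma \ref{l.zero}, $D\tau$ vanishes on the dense set $M_X$, so $\tau$ is constant.

If the flow of $Y$ commutes with that of $X$, then $Y_s=X_{t(s)}$ for a unique $t(s)$. The function $s\mapsto t(s)$ is additive, and it is continuous at $0$ by \eqref{e.nonrec}. So it is linear, and $Y$ is a constant multiple of $X$.
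\end{proof}

Although the proof passes through bi-Lipschitz maps, Theorem \ref{thm} does not hold for them in general. Suppose that a flow on a surface has a hyperbolic periodic orbit that separates the surface; this is an open condition. If $T$ is its period, the map equal to the identity on one side and to $X_T$ on the other is bi-Lipschitz and commutes with the flow. It is not a time-$t$ map.

\end{document}
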